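# Compressed Index in Nearly Attractor Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $s$ be a string of length $n$ over an integer alphabet of polynomial size, and let $\gamma$ be the size of any string attractor of $s$. We describe an index of $\gamma(\log\log n)^{2+o(1)}$ machine words that reports all $\mathrm{occ}$ occurrences of any pattern of length $m$ in $O((m+\mathrm{occ})\log^{O(1)}n)$ worst-case time, without access to $s$. It also estimates $\mathrm{occ}$ within a factor of two in $O(m\log^{O(1)}n)$ time. The previous space bound in terms of attractors was $O(\gamma\log\frac n\gamma)$. The new space is within a factor $(\log\log n)^{2+o(1)}$ of the size of every standard dictionary-based encoding. On some strings it is almost $\log n$ times smaller than the smallest bidirectional macro scheme, whose size is a lower bound for the earlier dictionary-based indexes. The bounds are stated for $\gamma\ge\log^2 n$.

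## 1 Introduction

An *attractor* of a string $s$ is a set $\Gamma$ of positions such that every substring of $s$ has an occurrence containing a position of $\Gamma$. Kempa and Prezza [11] showed that Lempel–Ziv parsings, grammars, run-length Burrows–Wheeler transforms and bidirectional macro schemes all induce attractors of at most proportional size. An index whose size is close to $\gamma=|\Gamma|$ therefore competes with all these compressors at once. How closely an index can approach $\gamma$ is a basic question of the area (see the survey [16]).

Navarro and Prezza [17] gave an index of $O(\gamma\log\frac n\gamma)$ words, and Christiansen et al. [6] reduced its search time to $O(m+(\mathrm{occ}+1)\log^\epsilon n)$. Later work replaced $\gamma$ by the string complexity $\delta\le\gamma$ and reached the optimal space as a function of $\delta$ [12, 13]. Recently, Kosolobov [14] built an index of $O(\delta\log\frac n\delta)$ words in one pass in compressed space, and Nishimoto and Tabei [18] supported updates. Other indexes are tied to one compressor [3, 7, 9].

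All these space bounds are $\Omega(b)$, where $b$ is the size of the smallest macro scheme [21]. So is the size of a smallest suffixient set [20]. The obstacle is that the indexes store explicit pointers between equal substrings. Bannai et al. [2] constructed, for every $\gamma$, strings with $b=\Omega(\gamma\log\frac n\gamma)$, so explicit pointers cannot remove the logarithmic factor.

We reduce this factor to $(\log\log n)^{2+o(1)}$ and keep the search time within a polylogarithmic factor of the optimum (Theorem 11). To our knowledge, this is the first index that reports all occurrences so fast in space that can be $o(b)$. The result concerns space. We do not optimize the polylogarithmic factor in the time, and, unlike in [14], the construction is only shown to be polynomial. We leave open exact counting in this space and the removal of the remaining factor.

Throughout, $s=s[0]\cdots s[n-1]$ begins and ends with two unique *sentinels*, whose positions belong to $\Gamma$. Patterns are nonempty and contain no sentinels. An occurrence is an interval of positions, and it is *anchored* if it contains a position of $\Gamma$. We write $\mathrm{occ}(x)$ for the number of occurrences of $x$. The *lex* order is the lexicographic one, and the *colex* order compares reversals. The notation $\tilde O$ hides factors $\log^{O(1)}n$, and $O^*$ hides factors $(\log^*n)^{O(1)}$. Words have $\Theta(\log n)$ bits. We freely use bit vectors with rank and select, prefix sums written in unary on such vectors, range minimum queries, and linear-space range reporting on a grid.

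## 2 Main Ideas

We first outline the two halves of the index.

The first half decides whether a string occurs in $s$. We build $O^*(\log n)$ graphs resembling de Bruijn graphs, each with $O^*(\gamma)$ edges. An edge of one graph is a short path in the previous graph. Explicit names for all edges would cost the usual logarithmic factor. Instead, we record which edges follow which in binary matrices whose rows are in colex order and whose columns are in lex order. We prove that the quadtrees of all these matrices have only $O^*(\gamma\log n)$ nodes in total, and a node costs $O(1)$ bits. Ranking an edge among the extensions of a shorter context is known from $n$-gram indexes [19] and succinct de Bruijn graphs [4], and quadtree-coded matrices are the $k^2$-trees of [5]. Our contribution here is the size bound.

The second half lists the occurrences. As usual [10], we find those containing a marked position and obtain the others by copying. Most copy pointers are now implicit and expensive to decode, so we sort them into $O(\log\log n)$ stages by the *frequency* of the copied strings. In the stage of frequency about $\mu$, decoding costs $\tilde O(\mu)$ time. It is performed only inside a sample of the text that holds an $\tilde O(1/\mu)$ fraction of the occurrences of any pattern. The copies that fit no stage turn out to need only $O(\log\log n)$ explicit pointers per attractor position and stage.

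## 3 Hierarchy of Frames

A *frame* is a set $V$ of substrings of $s$, called *vertices*, such that no vertex is a proper substring of another, and $s$ begins and ends with a vertex. The vertex occurrences are then ordered in the same way by their starts and by their ends.

The string spanned by two consecutive vertex occurrences is an *edge* from the first vertex to the second. It is a *loop* if the two vertices are equal. Every occurrence of an edge is spanned by two consecutive vertex occurrences. Hence no edge is a proper substring of another. We write a path, and the string it spells, as a sequence of edges. A frame can be transformed in two ways.

- **Join.** The edges become the new vertices. The new edges are the two-edge paths $ab$ that occur in $s$.
- **Thinning.** We remove a set $D$ of vertices without sentinels. Each vertex of $D$ must have at most one loop, and every edge between vertices of $D$ must be a loop.

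In a thinning, a *run of exponent* $k\ge0$ is a maximal sequence of $k+1$ consecutive occurrences of a removed vertex. A new edge is either an old edge or a path $a\ell^kb$ through a run with loop $\ell$.

The next lemma uses the deterministic coin tossing of Cole and Vishkin [8], as other locally consistent parsings do [14, 15]. Both lemmas of this section are proved in Appendix A.

**Lemma 1 (hierarchy).** *There are frames $V_0,\dots,V_L$ with $L=O^*(\log n)$ such that $V_0$ consists of the letters, $V_L$ has just two vertex occurrences, and step $\tau$, which turns $V_\tau$ into $V_{\tau+1}$, is a join or a thinning. In each frame, every position lies in $O(\log^*n)$ vertex occurrences and $O(\log^*n)$ edge occurrences.*

We speak of $\tau$-vertices and $\tau$-edges. Since every edge has an anchored occurrence, each frame has $O^*(\gamma)$ edges. Every later vertex is spanned by $\tau$-vertices, so the sets of vertex starts and vertex ends only shrink as $\tau$ grows.

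Consider an occurrence of a $\tau$-vertex or $\tau$-edge containing a position $p$. It has *type* $(i,j)$ if it begins at the $i$th closest $\tau$-vertex start at or before $p$ and finishes at the $j$th closest $\tau$-vertex end at or after $p$. There are $O^*(1)$ types. For fixed $p$, occurrences of the same type are nested, with the one from the later frame containing the other.

For a run with $k\ge1$, let $\pi$ be the distance between consecutive starts. Its *repetition* is the maximal interval of period $\pi$ containing the run. Its *flanks* are the two positions adjacent to the repetition. A position *touches* the run if it is in the repetition or is a flank.

**Lemma 2 (runs).**

*(a) Both flanks lie in the new edge through the run. If an interval contains the left flank and the first vertex of the run, then this vertex is the first of its run in every occurrence of the same string. The symmetric statement holds on the right.*

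*(b) For any position, the sum of $\log(k+2)$ over all runs it touches, in all steps, is $O^*(\log n)$.*

*(c) The sum of $\log(k+2)$ over all steps and all distinct pairs (removed vertex, exponent $k$) is $O^*(\gamma\log n)$.*

## 4 Quadtree Representation

A *table* assigns to each vertex $u$, called a *core*, a suffix-free set $X_u$ and a prefix-free set $Y_u$. All strings $xu$ with $x\in X_u$ and $uy$ with $y\in Y_u$ occur in $s$. The set $X_u$ is partitioned into *rows* and $Y_u$ into *columns*. Some triples $(x,u,y)$ for which $xuy$ occurs in $s$ are selected, and each puts a *point* into the row of $x$ and the column of $y$. Cores are listed in lex order on both axes, so the matrix is block diagonal.

A row is *compatible* with a string $z$ if one of its strings ends with $z$. A column is compatible with $z$ if one of its strings begins with $z$. Within each core, the rows compatible with any $z$ must form an interval, and so must the columns.

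We identify $x$ with the path $xu$ and $y$ with the path $uy$. A join has one table, $J$, and a thinning has two, $A$ and $B$.

| Table | Rows of core $u$ | Columns of core $u$ | Points |
|---|---|---|---|
| $J$ | edges entering $u$, colex | edges leaving $u$, lex | $(a,b)$ for each new edge $ab$ |
| $A$ | edges entering $u$, colex | paths $\ell^kb$, grouped by increasing $k$ | $(a,k)$ for each new edge $a\ell^kb$ |
| $B$ | paths $a\ell^k$, colex | edges leaving $u$, lex | $(a\ell^k,b)$ for each new edge $a\ell^kb$ |

The paths $\ell^kb$ and $a\ell^k$ here are those obtained from the new edges $a\ell^kb$ through $u$. The interval condition is clear except for the columns of $A$. There, a string that deviates from $\ell\ell\ell\cdots$ is compatible with at most one exponent, and a prefix of $\ell\ell\ell\cdots$ is compatible with all exponents above some threshold. In every table, $\sum_u(|X_u|+|Y_u|)=O^*(\gamma)$.

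A *square* is an aligned $2^h\times2^h$ submatrix, for $h$ from $0$ up to the first value at which one square covers the matrix. The nonempty squares are the nodes of the quadtree.

**Theorem 3.** *All tables of the hierarchy together have $O^*(\gamma\log n)$ nonempty squares.*

The proof, given in Appendix B, charges a square to a position of $\Gamma$. A position can be charged for many square sizes in one step only if extending its context in that step makes the context much rarer. These drops in frequency telescope over the steps.

**Lemma 4 (matrices).** *A matrix with $Q$ nonempty squares can be stored in $O(Q+\log^2n)$ bits so that the number of points preceding any cell, in row-major or column-major order, and the emptiness of any rectangle are found in $\tilde O(1)$ time. If the points have positive integer weights bounded by $n^{O(1)}$, then $O(Q\log\log n)$ further bits give the weight of any rectangle within a factor of two.*

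*Proof.* For each side length, list the nonempty squares in row-major order. For each horizontal strip of squares, write two bits per square for the upper children, and then two bits per square for the lower children. The ones in this bit vector are the nonempty squares of the next size, again in row-major order. Descend toward a cell, maintaining the range of its strip in the current list and the number of squares preceding its own. Each level takes $O(1)$ rank queries. Store the transposed matrix in the same way.

A rectangle splits into $O(\log^2n)$ products of dyadic intervals. Each product corresponds to a contiguous range in the row-major or column-major list for its shorter side. This decides emptiness. For weights, put a balanced tree over every list and store in each node the total weight below it, rounded up to a power of two. ∎

**Lemma 5 (ranks).** *With $O^*(\gamma\log n)$ bits for all steps, we can answer the following query in $\tilde O(1)$ time. The input is a proper, possibly empty, initial path of a potential new edge, together with a lex interval of old edges leaving its last vertex. The path is given by the lex and colex ranks of its edges, and by an exponent if needed. The output is the lex interval of new edges that begin with this path followed by an edge of the interval. The mirrored query, for colex intervals, is also supported.*

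In particular, a one-element interval tells us whether a path is a new edge and, if so, gives both its ranks.

*Proof.* Store the tables by Lemma 4. Bit vectors record the vertex degrees, the removed vertices, the loops, and the number of new edges that begin or end with each old edge. They convert ranks of edges to row and column numbers, since any edge leaving a core reveals the lex rank of that core. The exponents of each core are stored in increasing order as delimited binary numbers, which Lemma 2(c) allows.

An interval is bounded by two *cuts* in a sorted list. It suffices to count the new edges that precede the path followed by a cut $c$. If the path is empty, this is a prefix sum. Otherwise, a prefix sum counts the new edges whose first edge is smaller than the first edge $a$ of the path. In a join, we add the points of row $a$ before $c$. The mirrored query for a join uses a column instead.

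In a thinning, let the path be $a\ell^k$. Call an edge or a cut *low* if it precedes $\ell$ and *high* if it follows $\ell$. If there is no loop, everything is low. The new edges $a\ell^{k'}b$ to be counted are:

- for a low cut, those with $b$ low and $(k',b)<(k,c)$;
- for a high cut, those with $b$ low, and those with $b$ high and either $k'>k$, or $k'=k$ and $b<c$.

The terms with $k'\ne k$ are prefix sums along row $a$ of $A$, where a point is weighted by its number of low or high continuations $b$. The terms with $k'=k$ are counted in row $a\ell^k$ of $B$, if that row exists.

The rows of $B$ are the points of $A$, and their colex order obeys the mirror image of the same rule. So the number of rows preceding $c\,\ell^k$, for a cut $c$ among the entering edges, is given by $O(1)$ prefix sums over the points of $A$ in column-major order. Here the weights indicate whether $a$ is low or high in colex order. This locates row $a\ell^k$. It also turns an interval of entering edges into an interval of rows, and counting the points of column $b$ up to its two ends answers the mirrored query. All prefix sums have total weight $O^*(\gamma)$ per step. ∎

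## 5 Substring Search

**Theorem 6.** *There is a structure of $O^*(\gamma)$ words with the following property. After $\tilde O(m)$ preprocessing of a pattern $t$, it either reports that $t$ does not occur in $s$, or can answer the following queries in $\tilde O(1)$ time: given $i\le j$ and two intervals $C,C'$ of letters, does $c\,t[i..j]\,c'$ occur for some $c\in C$ and $c'\in C'$? With $O^*(\gamma\log\log n)$ words, it also gives the total number of such occurrences within a factor of two.*

*Proof.* We store the $0$-edges explicitly in both orders and apply Lemma 5 to all steps. To preprocess $t$, we list its vertices and the ranks of its edges, frame by frame. If a path that should be a new edge is missing, then $t$ does not occur.

Let $y=t[i..j]$. While $y$ contains a vertex, we maintain a colex interval $I$ of edges entering its first vertex and a lex interval $I'$ of edges leaving its last vertex. The invariant is that the sought occurrences are the occurrences of $y$ whose entering edge is in $I$ and whose leaving edge is in $I'$. Initially, $I$ and $I'$ come from $C$ and $C'$. If $y$ still contains a vertex after a step, Lemma 5 updates both intervals. The paths it needs are read from the lists for $t$. Consider the step after which $y$ contains no vertex, and weight each point by its number of occurrences in $s$.

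If this step is a join, then $y$ has one vertex, and the answer is the weight of $I\times I'$ in $J$.

If it is a thinning, then $y$ has $k+1$ vertices, all in one run. The sought occurrences fall into three classes.

1. The last vertex ends its run. These occurrences form a rectangle in $B$, with columns $I'$ and the interval of rows obtained from $I$ and $k$ as in Lemma 5.
2. Only the first vertex is at an end of its run. This requires $\ell\in I'$, and gives the rectangle of $A$ with rows $I$ and exponents greater than $k$.
3. The run extends on both sides. This requires $\ell\in I$ and $\ell\in I'$. Each run of exponent $k'\ge k+2$ then contributes $k'-k-1$ occurrences.

For the last class, store two rounded numbers with each exponent $k''$ of a core. They are the number $N_0$ of runs with $k'\ge k''$ and the sum $N_1$ of $k'-k''$ over those runs. For the least $k''\ge k+2$, the contribution is $N_1+(k''-k-1)N_0$. To decide existence, no weights are needed. ∎

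The theorem also applies to auxiliary strings of length $n^{O(1)}$, to which we add fresh sentinels. By binary search on letters, it lists the one-letter extensions of a string $x$, on either side, in $\tilde O(|x|)$ time plus $\tilde O(1)$ per extension.

**Lemma 7 (marks).** *For any set $M$ of marked positions, $O^*(\gamma+|M|)$ words suffice to report the occurrences of $t$ that contain a mark, in $\tilde O(m)$ time plus $\tilde O(1)$ per occurrence.*

*Proof.* For $p\in M$, let $y_p$ be the string strictly between $p$ and the previous mark, or the prefix before $p$ if there is none. Append to $s$ the strings $\#\,y_p\,a_p\,b_p\,s[p..n-1]$, where $\#$, $a_p$ and $b_p$ are new letters. Number the letters $a_p$ in the colex order of $y_p$, and the letters $b_p$ in the lex order of $s[p..n-1]$. The positions of the new letters, together with $\Gamma$, form an attractor of the result.

For each $i$, binary search with Theorem 6 finds the interval of letters $a_p$ that can follow $t[0..i-1]$ (all of them if $i=0$). Likewise it finds the interval of letters $b_p$ that can precede $t[i..m-1]$. Range reporting on the points $(a_p,b_p)$ returns the occurrences whose leftmost mark is at offset $i$. ∎

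## 6 Reporting All Occurrences

**Stages.** The *frequency* $f(x)$ is the maximum number of pairwise disjoint occurrences of $x$. Let $\mu_0=0$ and $\mu_{i+1}=\lfloor2(\mu_i+1)^{5/4}\rfloor$. This sequence reaches $n$ after $O(\log\log n)$ terms, and each pair $\mu'<\mu$ of consecutive terms defines a *stage*. We describe one stage.

A string is *heavy* if $f(x)>\mu'$ and *rare* if $f(x)\le\mu$. It can be both. Substrings of heavy strings are heavy, and superstrings of rare strings are rare. Put
$$\rho=\Bigl\lceil c\,\log^3n\cdot\frac{\mu}{\mu'+1}\Bigr\rceil$$
for a large constant $c$. Then $\rho^4=\tilde O(\mu'+1)$.

A *landmark* is a rare edge, of any frame, that has no rare edge of any frame as a proper substring. Every rare edge contains a landmark. Occurrences of one type are nested, so a position lies in only $O^*(1)$ landmark occurrences. Hence there are $O^*(\gamma)$ landmarks, and each occurs $O^*(\mu)$ times.

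A *link* is the string spanned by two consecutive landmark occurrences. We add two end links: the prefix of $s$ through the first landmark, and the suffix from the last one. A position lies in $O^*(1)$ link occurrences, so there are $O^*(\gamma)$ distinct links. We store their lengths and sort them in both orders with range minima, so that the longest common prefix or suffix of two links is available in $O(1)$ time.

A *gap* is a maximal interval containing no position of $\Gamma$. Consider the gaps and the anchored occurrences of links. For the longest heavy prefix and the longest heavy suffix of each, we choose one occurrence in $s$, called its *sample*. The choice is made by the next lemma, which is proved in Appendix C.

**Lemma 8 (samples).** *For any set of heavy strings, one can choose an occurrence of each so that, for every string $y$, only $O(\log^2n)\cdot\mathrm{occ}(y)/(\mu'+1)$ occurrences of $y$ lie inside chosen ones.*

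An occurrence is *sampled* if it lies inside a sample. A landmark has at most $\rho$ sampled occurrences. The sampled landmark occurrences form $O^*(\gamma)$ stretches of consecutive ones. We cut the stretches into $O^*(\gamma)$ *chunks* of at most $\rho$ landmarks each.

The *window* of $p\in\Gamma$ consists of the landmark occurrences containing $p$ and $\rho+1$ more on each side, as far as they exist. To *read* a chunk or a window is to obtain its landmarks, their positions and all adjacent links.

**Lemma 9 (listing).** *With $O^*(\gamma)$ words, we can read any chunk or window in $\tilde O(\rho^2)$ time and list the sampled occurrences of any landmark in $\tilde O(\rho^4)$ time.*

*Proof.* Write $s$ as the alternating sequence of its links and landmarks, each regarded as one letter. A subsequence of consecutive letters spells a substring of $s$, and an anchored occurrence of that substring yields the same letters. So the letters covering positions of $\Gamma$, with the two end links, form an attractor of size $O^*(\gamma)$.

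Append the sequence of each chunk and each window, preceded by a new letter of its own. The attractor size remains $O^*(\gamma)$, and we apply Theorem 6. Reading is repeated right extension of the new letter. Positions follow from one stored position per chunk or window and the stored lengths.

The extended string has $O^*(\gamma\rho^2)$ distinct substrings of length at most $2\rho+1$. Thus only $O^*(\gamma/\rho)$ landmarks are the last letter of more than $\rho^3$ such substrings. For these landmarks we store the sampled occurrences explicitly. For any other landmark, we enumerate all its left extensions up to this length in $\tilde O(\rho^4)$ time. The extensions that begin with the letter of a chunk give the sampled occurrences. ∎

**Equations and marks.** An *equation* is a pair of equal substrings of $s$, given by their positions. It copies an occurrence lying inside either side to the other side. For a nonempty string $X$ without sentinels, let $\mathrm{top}(X)$ be the last $\tau$ such that $X$ contains a $\tau$-vertex. Note that $\mathrm{top}(X)<L$.

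We mark all positions of $\Gamma$ and the start of every chunk. We also create the following equations and marks, together with their mirror images.

**(E1)** Equate the longest heavy prefix of each gap, and of each anchored link occurrence, with its sample.

For the other rules, let $G$ be a gap that has a rare prefix. Let $Z$ be its shortest rare prefix, and let $r=\mathrm{top}(Z)+1$.

**(E2)** Let $v_1,v_2,\ldots$ be the $(r-1)$-vertex occurrences from the start of $G$ onward. If step $r-1$ is a thinning, it removes $v_1$, and we let $v_e$ be the last vertex of that run. Otherwise let $e=1$. Mark the starts of $v_1$, $v_2$ and $v_e$. For each of the edges leaving $v_1$ and $v_e$, delete its first and last position, intersect the rest with $G$, and equate the result with an anchored occurrence. If $e\ge2$, also equate the part of $G$ spanned by $v_2,\dots,v_e$ with its shift by one period to the left.

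**(E3)** If $G$ contains an $r$-vertex, let $Y$ be the prefix of $G$ ending with the first one. Take the longest prefix of $G$ that has an occurrence with a position of $\Gamma$ among its first $|Y|$ letters. Equate the prefix with that occurrence.

**(E4)** Let $\mathrm{up}(h)$ and $\mathrm{down}(h)$ be the sets of numbers in $[0..L]$ obtained by rounding $h$ up, respectively down, to a multiple of a power of two. Each has $O(\log\log n)$ elements. Collect the following *fragments*.

- For each $\lambda\in\mathrm{up}(r)$ such that $G$ contains a $\lambda$-vertex, mark the start of the first one and take the suffix of $G$ from this mark.
- For each $p\in\Gamma$, let $I_p$ be the longest interval ending at $p-1$ that contains no rare edge of any frame and no sentinel. If $I_p$ is nonempty, then for each $\lambda\in\mathrm{down}(\mathrm{top}(I_p))$ consider the last rare $\lambda$-edge ending before $p$, if there is one. Take the interval from the start of its second vertex to the end of the next rare $\lambda$-edge, or to the end of $s$ if there is none.

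Discard repeated intervals, sort the fragments in lex order, and equate the longest common prefixes of every two neighbours.

Linking lexicographic neighbours is the device used in [9, 20], and the rounding is the familiar two-hop decomposition of intervals [1].

A stage has $O^*(\gamma\log\log n)$ equations and marks. Each equation has a side that lies in the gap, link occurrence or fragment from which it arose. These sides, over all stages, cover each position only $\tilde O(1)$ times. This is clear for gaps and links. A fragment of the second kind that covers a position $x$ ends with a rare $\lambda$-edge containing $x$, or with the first one after $x$, or at the end of $s$. So there are $O^*(1)$ such fragments for each stage and each $\lambda$.

Consequently, there are only $\tilde O(\mathrm{occ})$ pairs of an equation and an occurrence of $t$ inside one of its sides. We sort the sides by their starts and store range maxima over their ends. This lists the sides containing a given interval in $\tilde O(1)$ time each.

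**Searching for $t$.** We keep the occurrences found so far in a balanced tree.

1. Compute an estimate between $\mathrm{occ}$ and $2\,\mathrm{occ}$ by Theorem 6, and stop if it is zero. Find the occurrences containing a mark by Lemma 7. At least one of them contains some $p\in\Gamma$.

2. In each stage with $\mu'$ below the estimate, read the window of this $p$. It shows the landmarks inside $t$, or shows that there are more than $\rho$ of them. If there are between $1$ and $\rho$, list the sampled occurrences of the first one and read their chunks. Report every occurrence of $t$ whose landmarks lie in one of these chunks. To test a candidate, compare its landmarks and inner links with those in the window. Then check the two ends of $t$ by the longest common suffix and the longest common prefix of the outer links.

3. Process each found occurrence $o$ once. Copy it by all equations that have a side containing it. In each stage in which $o$ is sampled, also make the following *move* and its mirror image. Find the last sampled landmark occurrence $W$ that ends no later than $o$, by a predecessor search among the chunks and by reading one chunk. Suppose that $W$ starts before $o$ and that the link beginning with $W$ contains $o$. List the sampled occurrences of the same landmark and read their chunks. Copy $o$ to each of them whose following link agrees with the link of $W$ through the end of $o$.

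**Time.** Step 1 takes $\tilde O(m+\mathrm{occ})$ time. Step 2 takes $\tilde O(\rho^4)=\tilde O(\mu'+1)=\tilde O(\mathrm{occ})$ time per stage. The equations take $\tilde O(\mathrm{occ})$ time. Whether $o$ is sampled is decided by a predecessor search among the maximal samples. By Lemma 8, a stage makes $\tilde O(\mathrm{occ}/(\mu'+1))$ moves, each in $\tilde O(\rho^4)=\tilde O(\mu'+1)$ time. The total is $\tilde O(m+\mathrm{occ})$.

**Correctness.** Everything reported is an occurrence of $t$. It remains to prove the converse.

**Lemma 10 (completeness).** *The search finds every occurrence of $t$.*

*Proof.* Order strings by the *key* $(\mathrm{top}(X),|X|)$, compared lexicographically. A proper substring has a smaller key. An occurrence without marks lies in a gap. It determines the prefix of the gap that ends with it and the suffix of the gap that begins with it. Its key is the smaller of the keys of these two strings.

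Suppose that $o$ is a missed occurrence of least key. It contains no mark. By symmetry, assume that its key is that of the prefix $X$ of its gap $G$. We use the following consequence of minimality.

$(\star)$ *If a string with key at most that of $X$ contains $t$, then the corresponding copy of $t$ in any anchored occurrence of that string is found.*

Indeed, that copy either contains a position of $\Gamma$ or has a smaller key than $o$.

Take the stage with $\mu'<f(X)\le\mu$, so that $X$ is both heavy and rare. By (E1), $o$ is equated with a sampled occurrence $o_1$.

*Case 1: $t$ contains a landmark.* Since $\mathrm{occ}\ge f(X)>\mu'$, step 2 runs for this stage. If the landmarks of $o_1$ lie in one chunk, step 2 finds $o_1$. Otherwise $o_1$ contains the start of a chunk and is found in step 1. In both cases (E1) yields $o$.

*Case 2: $X$ contains a landmark and $t$ does not.* Let $X'$ be the suffix of $X$ that begins with its last landmark. This landmark starts before $t$, and $X'$ contains no other landmark. So every occurrence of $X'$ is a prefix of a link.

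The copy of $t$ in an anchored occurrence of $X'$ is found, by $(\star)$. The link beginning there is anchored, and $X'$ is heavy. Hence (E1) carries this copy into a sample, together with all of $X'$. The sample containing $o_1$ also contains $X'$, so a move finds $o_1$, and (E1) yields $o$.

In the remaining cases, $X$ contains no rare edge. Let $Z$ and $r$ be as in the rules for $G$. Then $Z$ is a prefix of $X$ and $\mathrm{top}(X)\ge r-1$.

*Case 3: $\mathrm{top}(X)=r-1$.* The $(r-1)$-vertices inside $X$ are $v_1,\dots,v_j$ for some $j\le e$. The occurrence $o$ is a suffix of $X$ and contains none of the marked starts of $v_1,v_2,v_e$. There are two possibilities.

If $o$ lies in the span of $v_2,\dots,v_e$, then its shift by one period has a smaller key and is found. Otherwise $o$ lies strictly inside the edge leaving $v_1$ or the edge leaving $v_e$. The interior of that edge contains no $(r-1)$-vertex, so its key is smaller than that of $X$ and $(\star)$ applies. Either way, (E2) yields $o$.

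Now assume $\mathrm{top}(X)\ge r$. Take an anchored occurrence $\hat X$ of $X$, containing $p\in\Gamma$, and let $X_1$ be its part before $p$.

*Case 4: $X_1$ contains no $r$-vertex.* Then $p$ is among the first $|Y|$ letters of $\hat X$. So the prefix chosen in (E3) contains $X$. Since $X$ contains $Y$, the other side of that equation begins with an anchored occurrence of $X$. By $(\star)$, (E3) yields $o$.

*Case 5: $h=\mathrm{top}(X_1)\ge r$.* For $\lambda\in[r..h]$, let $g_\lambda$ be the first $\lambda$-vertex in $\hat X$. It lies in $X_1$. The edge entering $g_\lambda$ starts before $\hat X$. It ends after the prefix $Z$, because $Z$ contains no $\lambda$-vertex. So this edge contains $Z$ and is rare. No later $\lambda$-edge ending inside $\hat X$ is rare, because such an edge lies inside $\hat X$.

The interval $I_p$ contains $X_1$ but not the rare edge entering $g_r$. Thus it starts after the last $r$-vertex start preceding $\hat X$. Since the sets of starts only shrink, every $\lambda$-vertex in $I_p$ with $\lambda\ge r$ lies in $X_1$. Therefore $\mathrm{top}(I_p)=h$.

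Let $\lambda$ be the number in $[r..h]$ divisible by the highest power of two. It belongs to both $\mathrm{up}(r)$ and $\mathrm{down}(h)$. Let $X_2$ be the suffix of $X$ that begins with its first $\lambda$-vertex. Rule (E4) creates a fragment beginning with $X_2$ in $G$, and another beginning with $X_2$ in $\hat X$. The start of the former is marked, so $o$ lies inside $X_2$.

All fragments between these two in lex order also begin with $X_2$. Their equations connect $o$ with the copy of $t$ in $\hat X$, which is found by $(\star)$.

Every case contradicts the choice of $o$. ∎

**Construction and space.** Given $s$ and $\Gamma$, all components are computed from their definitions in polynomial time. Only Lemma 8 uses randomness, and its outcome can be verified and retried. The estimate takes $O^*(\gamma\log\log n)$ words. Each of the $O(\log\log n)$ stages takes $O^*(\gamma\log\log n)$ words, including its share of the structure of Lemma 7. We have proved the following.

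**Theorem 11.** *Let $s$ be a string of length $n$ over the alphabet $\{0,1,\ldots,n^{O(1)}\}$, with an attractor of size $\gamma\ge\log^2n$. There is an index of $\gamma(\log\log n)^2(\log^*n)^{O(1)}$ machine words that reports all $\mathrm{occ}$ occurrences of any pattern of length $m$ in $O((m+\mathrm{occ})\log^{O(1)}n)$ time and estimates $\mathrm{occ}$ within a factor of two in $O(m\log^{O(1)}n)$ time. Queries are deterministic and do not access $s$. Given the attractor, the index is built in expected polynomial time.*

## A Hierarchy of Frames (Missing Proofs)

**Proof of Lemma 1.** We repeat the following round and stop as soon as two vertex occurrences remain.

First make two joins, so that each vertex is a pair $(e,e')$ of former edges. Remove the vertices $(e,e)$. They contain no sentinel, and the only edges between them are the loops $(e,e,e)$. Afterwards, consecutive vertex occurrences are different strings, because their first components differ.

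Next, colour these vertices by distinct $O(\log n)$-bit numbers. At each further join, colour a new vertex by the lowest bit position in which the colours of its two old vertices differ, together with the value of that bit in the first. Consecutive colours stay distinct, and after $O(\log^*n)$ joins there are $O(1)$ colours [8].

Make two more joins. Remove the vertices without sentinels whose middle colour exceeds both other colours. No two removed occurrences are consecutive, and every sufficiently long constant number of consecutive occurrences includes a removed one.

A round thus removes a constant fraction of any sequence of consecutive occurrences, up to an additive constant. It also decreases their total number, so there are $O(\log n)$ rounds. The occurrences containing a fixed position are consecutive, and a join increases their number by at most one. Hence this number stays $O(\log^*n)$. The number of edge occurrences containing the position is at most one larger. ∎

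**Proof of Lemma 2.** Let $u$ be the vertex of a run with $k\ge1$. A smaller period than $\pi$ would put a third occurrence of $u$ into the loop, so $\pi$ is the shortest period of the repetition. Any vertex that is a factor of the periodic word either occurs in the loop or contains $u$, and so equals $u$. Thus the vertices inside the repetition are exactly those of the run. In particular, different runs have different repetitions, even across steps, since no vertex remains there after the thinning.

(a) The neighbouring vertices are not inside the repetition, so the new edge contains both flanks. The left flank is at most $\pi$ positions before the first $u$ and breaks the period. It therefore excludes a preceding loop in any occurrence.

(b) By (a), a position $p$ touches $O^*(1)$ runs per step, which accounts for those with $k<36$. For any other touched run, at least $k\pi/3$ positions of the repetition lie on one side of $p$. Consider the runs for which this is the right side. Their periods are distinct. If $\pi<\pi'$ are two of them, the Fine–Wilf periodicity lemma gives $k\pi/3<\pi+\pi'$, so $k/6<\pi'/\pi$. The product of the numbers $k/6$ therefore telescopes to at most $n^2$. The left side is symmetric.

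(c) For $k\ge1$, take an anchored occurrence of the repetition with its flanks. It gives a run with the same vertex and exponent that is touched by a position of $\Gamma$. Now apply (b). There are $O^*(\gamma)$ pairs with $k=0$ per step. ∎

## B Quadtree Representation (Missing Proofs)

Suppose that the vertex occurrences have nonnegative weights with sum $W$. Let $\nu(z[u]z')$ be the total weight of the indicated $u$ over all occurrences of $zuz'$.

Fix a table and a square side $d$. The *witness* of a triple $(x,u,y)$ is $(x^*,u,y^*)$. Here $x^*$ is the shortest suffix of $x$ compatible with at most $d$ rows, and $y^*$ is the shortest prefix of $y$ compatible with at most $d$ columns. For a fixed core, the strings $x^*$ are suffix-free and the strings $y^*$ are prefix-free. The points with a given witness lie in at most four squares of side $d$.

**Lemma 12 (witnesses).** *Let $N=\sum_u(|X_u|+|Y_u|)$. Suppose that each $xu$ with $x\in X_u$, and each $uy$ with $y\in Y_u$, has an occurrence in which $u$ has weight at least one. Then all but $O(1+N/d+W/\sqrt d)$ nonempty squares of side $d$ contain a point whose witness has nonempty $x^*,y^*$ and satisfies*
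$$\nu(z[u]y^*)<\frac{\nu(z[u])}{\sqrt d},\qquad \nu(x^*[u]z')<\frac{\nu([u]z')}{\sqrt d}\tag{1}$$
*for all proper suffixes $z$ of $x^*$ and all proper prefixes $z'$ of $y^*$. We may also require that $x^*u$ is not a suffix of the loop at $u$ in table $A$, and that $uy^*$ is not a prefix of that loop in table $B$.*

*Proof.* The left and lower sides of the diagonal blocks form a monotone path of length at most $N$. The points of a core with at most $d$ rows or at most $d$ columns are within distance $d$ of this path. They occupy $O(1+N/d)$ squares. For all other cores, $x^*$ and $y^*$ are nonempty.

Fix such a core. Assign each $y^*$ to the vertical strip of width $d$ that contains its first compatible column. For a strip $S$, let $\nu_S(z)$ be the sum of $\nu(z[u]y^*)$ over the strings $y^*$ assigned to $S$. Call $z$ *dense* for $S$ if it is compatible with $R(z)>d$ rows and $\nu_S(z)\ge\nu(z[u])/\sqrt d$.

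A point violating the first inequality of (1) lies in $S$ or the next strip, for the strip $S$ of its $y^*$. Its row is compatible with a suffix-minimal dense string $z$. The assumption on weights gives
$$R(z)\le\nu(z[u])\le\sqrt d\,\nu_S(z),$$
and these $R(z)$ rows meet at most $3R(z)/d$ horizontal strips.

The minimal dense strings are suffix-free, so their values $\nu_S(z)$ sum to at most $\nu_S(\varepsilon)$. The strings $y^*$ are prefix-free, so $\sum_S\nu_S(\varepsilon)\le\nu([u])$. Over all cores, the violating points therefore occupy at most $6W/\sqrt d$ squares. The second inequality is symmetric.

Finally, at most one $x^*$ per core makes $x^*u$ a suffix of the loop. Its points lie in two horizontal strips of a core with more than $d$ columns. This excludes $O(N/d)$ more squares. Table $B$ is symmetric. ∎

**Proof of Theorem 3.**

**Part i: weights.** On the $\tau$-vertex occurrences, draw arcs in both directions between consecutive occurrences. If step $\tau$ is a thinning, also draw arcs from every vertex of a run to the first and last vertices of that run. Only $O(j^2)$ vertices are reachable from a given one by at most $j$ arcs. Hence $\sum_v(1+\mathrm{dist}(v',v))^{-3}\le c_0$ for all $v'$, where $c_0$ is a constant.

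Define weights for $\tau=L,L-1,\dots,0$ by
$$w_\tau(v)=\sum_{v'}\beta_\tau(v')\,(1+\mathrm{dist}(v',v))^{-3}.$$
Here $\beta_\tau(v')$ is the sum of three terms:

- $1/n$;
- one unit for each string of the tables of step $\tau$, placed at the core of one chosen occurrence of that string;
- $w_{\tau+1}(v'')/(4c_0)$ for each $(\tau+1)$-vertex occurrence $v''$ that shares its start or its end with $v'$.

The total weights satisfy $W_\tau\le O^*(\gamma)+W_{\tau+1}/2$, so $W_\tau=O^*(\gamma)$. Lemma 12 applies, and its exceptional squares number $O^*(\gamma)$ per step over all sides $d$.

For an interval $I$ containing a $\tau$-vertex occurrence $v$, let $\nu_\tau(I,v)$ be the total weight of the copies of $v$ in all occurrences of the string $I$. This number lies between $1/n$ and $n^{O(1)}$. The definitions give three properties.

- **(P1)** Enlarging $I$ does not increase $\nu_\tau(I,v)$.
- **(P2)** If $v'$ reaches $v$ by at most $j$ arcs in every occurrence of $I$, then $\nu_\tau(I,v')\le(1+j)^3\nu_\tau(I,v)$.
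- **(P3)** If a $(\tau+1)$-vertex $v''$ in $I$ shares its start or end with $v$, then $\nu_{\tau+1}(I,v'')\le4c_0\,\nu_\tau(I,v)$.

**Part ii: charging.** For each witness supplied by Lemma 12, take an anchored occurrence of $x^*uy^*$, containing some $p\in\Gamma$. Charge the witness to the *event* consisting of the table, the position $p$ and this occurrence of $u$.

In a join, the occurrence lies within the two edges adjacent to $u$. In a thinning, it lies within the new edge through $u$, because a kept vertex cannot lie strictly inside a new edge. Moreover, $u$ is the first vertex of its run for table $A$ and the last for table $B$, by the final condition of Lemma 12. So each $p$ has $O^*(1)$ events per step.

An event and a side $d$ determine the witness, by suffix-freeness and prefix-freeness. It remains to show that the events of one $p$ receive $O^*(\log n)$ charges in total.

Let $D_\tau$ be $3$ plus the largest exponent of a run touched by $p$ in step $\tau$, or just $3$ if there is none. By Lemma 2(b), $\sum_\tau\log D_\tau=O^*(\log n)$.

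**Part iii: $p$ lies outside the core.** By symmetry, assume that $p$ is to the left of $u$. Let $v_\tau$ be the first $\tau$-vertex starting after $p$, as long as one exists. Let $I_\tau$ be the interval from $p+1$ to the end of $v_\tau$, and put $\varphi_\tau=\nu_\tau(I_\tau,v_\tau)$. Let $I$ be the interval from $p+1$ to the end of $u$.

The interval $I$ spells $zu$ for a proper suffix $z$ of $x^*$, and $zuy^*$ is a prefix of $I_{\tau+1}$. By (1) and (P1), a charge with side $d$ implies
$$\sqrt d<\nu_\tau(I,u)/\nu_\tau(I_{\tau+1},u).$$
We claim that
$$\nu_\tau(I,u)\le O(D_\tau^3)\,\varphi_\tau,\qquad \varphi_{\tau+1}\le O(D_\tau^3)\,\nu_\tau(I_{\tau+1},u).\tag{2}$$

In a join, $u=v_\tau$, and $v_{\tau+1}$ has the same start, so (2) follows from (P3). In a thinning, $u$ and $v_\tau$ belong to one run, and $v_{\tau+1}$ follows that run. If $p$ touches the run, or the exponent is zero, all three are within $D_\tau$ arcs of one another. Otherwise both intervals contain the left flank. By Lemma 2(a), $v_\tau$ is then the first vertex of its run in all their occurrences. So $u$ reaches $v_\tau$ by at most one arc, and $v_{\tau+1}$ reaches either end of the run by at most two. Now (P1)–(P3) give (2).

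The same argument with $v_\tau$ in place of $u$ gives $\varphi_{\tau+1}\le O(D_\tau^3)\varphi_\tau$ at every step, whether or not there is an event. If a thinning keeps $v_\tau$, this is simply (P3). The quantities
$$\log(\varphi_\tau/\varphi_{\tau+1})+c_1\log D_\tau$$
are therefore at least one for a suitable constant $c_1$, and by (2) each bounds the charges of an event in step $\tau$ up to a constant factor. Their sum telescopes to $O^*(\log n)$.

**Part iv: $p$ lies in the core.** Group these events by the name of the table ($J$, $A$ or $B$) and by the type of the core at $p$. There are $O^*(1)$ groups, and the last event of a group receives $O(\log n)$ charges.

Consider two successive events of a group, with cores $u\subseteq u'$ in steps $\tau<\tau'$. The occurrence $u'$ is spanned by $(\tau+1)$-vertices. So it contains an edge adjacent to $u$ if step $\tau$ is a join, and the whole new edge through $u$ if it is a thinning. In either case it contains $x^*u$ or $uy^*$. By (1) with empty $z$ and $z'$, a charge to the earlier event implies
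$$\sqrt d<\nu_\tau(u,u)/\nu_\tau(u',u).\tag{3}$$

For $\sigma\in[\tau..\tau']$, let $g_\sigma$ be the last $\sigma$-vertex in $u'$ that starts at or before $p$. Thus $g_{\tau'}=u'$. For $\sigma<\tau'$, let $g$ be the $\sigma$-vertex with the same start as $g_{\sigma+1}$.

In a join, $g_\sigma$ is $g$ or its successor. In a thinning, $g_\sigma$ is $g$ or belongs to the following run, whose entire new edge then lies in $u'$. In the latter case, either $p$ touches this run or $g_\sigma$ is its last vertex. So $g$ always reaches $g_\sigma$ by at most $D_\sigma$ arcs, in every occurrence of $u'$.

Finally, all vertices from $u$ to $g_\tau$ contain $p$, so there are $O(\log^*n)$ of them. By (P2) and (P3),
$$\nu_{\tau'}(u',u')\le O^*(1)\cdot\nu_\tau(u',u)\prod_{\sigma=\tau}^{\tau'-1}O(D_\sigma^3).$$
Together with (3), this bounds the charges of the earlier event by a constant times
$$\log\frac{\nu_\tau(u,u)}{\nu_{\tau'}(u',u')}+O^*(1)+\sum_{\sigma=\tau}^{\tau'-1}O(\log D_\sigma).$$
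These bounds telescope to $O^*(\log n)$ within each group. Summing over $p\in\Gamma$ proves the theorem. ∎

## C Reporting All Occurrences (Missing Proofs)

**Proof of Lemma 8.** We treat the strings with lengths in $(2^{j-1},2^j]$ separately for each $j$. A *block* is an interval of length $2^{j+1}$ starting at a multiple of $2^j$, truncated at the end of $s$. Each string under consideration occurs in at least $(\mu'+1)/3$ blocks. Its leftmost occurrence in a block is a *candidate* of that block.

Select each block independently with probability $\min\{1,c\log n/(\mu'+1)\}$. With high probability, every string has a candidate in a selected block, and we choose one such candidate.

Fix a substring $y$ and put $\beta=\mathrm{occ}(y)/(\mu'+1)$. A candidate has more than $\mu'$ disjoint occurrences, so it contains at most $\beta$ occurrences of $y$. We may assume $\beta\ge1$. Define the *load* of a block as the number of occurrences of $y$ inside its candidates. We show that every load is $O(\beta)$.

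Each candidate contains one of at most four fixed positions of the block. Consider the candidates containing one such position $x$. Their occurrences of $y$ that avoid $x$ lie in the candidate reaching farthest left or in the one reaching farthest right. There are at most $2\beta$ of these.

Suppose that the block has more than two occurrences of $y$ containing $x$. By the periodicity lemma, they form an arithmetic progression whose difference is the shortest period of $y$. They lie in one maximal subinterval $P$ of the block with that period. A candidate containing one of them either reaches an end of $P$ or lies inside $P$. In the latter case it starts within the first period of $P$, since it is leftmost. So it contains a suffix of the progression, or a prefix with at most the first term omitted. These occurrences therefore number at most $2\beta+2$.

The loads sum to at most $2\,\mathrm{occ}(y)$, so the expected total load of the selected blocks is $O(\beta\log n)$. By the Chernoff bound, the total is $O(\beta\log n)$ with high probability, simultaneously for all substrings $y$ of $s$. Summing over $j$ completes the proof. ∎
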